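\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Surfaces with small eigenfunctions]{Surfaces with small eigenfunctions: the Gaussian bound and the rigidity of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Plane waves on a flat surface have fourth moment $3/2$, while Berry's random wave model predicts the value $3$ in negative curvature. We prove that on every closed surface of negative or of positive curvature, all real high frequency eigenfunctions have fourth moment at least $3-o(1)$. The bound is sharp, and equality is equivalent to equidistribution of mass at all scales above the wavelength. The value $3/2$ characterizes flat surfaces. We also prove, with no integrability assumption, that a metric close to a flat one on the two-torus is flat if it has a uniformly bounded eigenbasis. The same holds for surfaces with integrable geodesic flow, unless the flow is periodic on an open set.
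\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We study how far the geometry of a closed connected Riemannian manifold $(M,g)$ forces its eigenfunctions to be large. Let $\Delta\ge 0$ be the Laplacian, let $V$ be a smooth real potential, and write
\[
(\Delta+V)\phi_j=\lambda_j^2\phi_j,\qquad \|\phi_j\|_2=1,\qquad \operatorname{vol}(M)=1 .
\]
We add a constant to $V$, if necessary, to make the eigenvalues nonnegative.

On a flat torus with $V=0$, the constant $1$ and the functions $\sqrt2\cos\langle k,x\rangle$, $\sqrt2\sin\langle k,x\rangle$ form a uniformly bounded orthonormal eigenbasis. Its nonconstant members have $\int\phi^4=3/2$. For a chaotic geodesic flow, Berry's model \cite{Be} predicts Gaussian values, hence unbounded sup norms and $\int\phi_j^4\to3$. The comparison leads to two problems, of which the first was posed by Toth and Zelditch \cite{TZ}.

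\begin{itemize}
\item {\bf Problem}: {\it Must a manifold with a uniformly bounded orthonormal eigenbasis be flat?}
\item {\bf Problem}: {\it On which manifolds can eigenfunctions have a smaller fourth moment than random waves?}
\end{itemize}

Toth and Zelditch proved flatness when $\Delta$ is quantum completely integrable, under a finiteness condition on the moment map and a bound on multiplicities. They conjectured that classical integrability suffices when all eigenbases are bounded \cite[Conjecture 4.3]{TZ}. He, Wang, Zhang and Zhu \cite{HWZZ} have recently constructed bounded eigenbases on the round spheres $S^d$, $d\ge3$. So the first problem, as stated, can have a positive answer only for surfaces.

From now on $M$ is a smooth closed surface, with curvature $K$, area measure $dA$ and geodesic flow $G^t$. Our first theorem gives the lower bound in Berry's prediction for the fourth moment, for every eigenfunction of every negatively curved surface.

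\begin{theo}\label{GAUSS}
Let $\phi_j$ be any sequence of real normalized eigenfunctions of $\Delta+V$ with $\lambda_j\to\infty$.

\smallskip
(a) Suppose that $K<0$ almost everywhere, or that $K>0$ almost everywhere, or that $G^t$ is Anosov, or that the sequence has Liouville measure as its quantum limit. Then
\[
\liminf_{j\to\infty}\int_M\phi_j^4\,dA\ \ge\ 3 .
\]

(b) In each of these cases, $\int\phi_j^4\,dA\to3$ if and only if the mass equidistributes at all scales above the wavelength, in the sense that
\begin{equation}\label{PLANCK}
\|e^{-r_j^2\Delta}(\phi_j^2)-1\|_2\to0\qquad\text{whenever }\lambda_jr_j\to\infty .
\end{equation}

(c) On an arbitrary surface $\liminf\int\phi_j^4\,dA\ge3/2$, and equality implies that $g$ is flat. Every flat surface has a sequence giving equality, with $V=0$.
\end{theo}

The constant $3$ is sharp. A random unit vector in an $N$-dimensional real eigenspace of the round $S^2$ has expected fourth moment $3N/(N+2)$. Hence {\it the minimum of $\int\phi^4$ over real normalized spherical harmonics of degree $l$ tends to $3$ as $l\to\infty$.}

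Our proof of (a) applies to all real quasimodes with spectral width $o(1)$ in $\lambda$. In that class $3$ is also sharp on every negatively curved surface, by the same random construction and the local Weyl law of \cite{Ber}. For an ergodic geodesic flow, (a) applies to a density one subsequence of every real eigenbasis, by the quantum ergodicity theorem.

The closest earlier results on the fourth moment are arithmetic. The Gaussian value was obtained for Hecke--Maass forms by Buttcane and Khan \cite{BK} under the Lindel\"of hypothesis, and for dihedral forms by Humphries and Khan \cite{HK}. Averages of $L^4$ norms over eigenbases were studied by Sogge and Zelditch \cite{SZ}. For general surfaces of nonvanishing curvature, Wang and Zhang \cite{WZ} recently proved that the third moment tends to zero. Theorem \ref{GAUSS} needs neither arithmetic nor quantum unique ergodicity.

Our second theorem concerns the first problem.

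\begin{theo}\label{RIGID}
(a) There is an integer $k$ such that every flat metric on $T^2$ has a $C^k$ neighbourhood with the following property. If a smooth metric $g$ in it is not flat, then for every $V$, every orthonormal eigenbasis of $\Delta+V$ and every $\e>0$,
\begin{equation}\label{GROWTH}
\lambda^{-2}\sum_{\lambda_j\le\lambda}\|\phi_j\|_\infty^2\ \ge\ \lambda^{1/3-\e}
\end{equation}
for all large $\lambda$.

\smallskip
(b) Let $(M,g)$ be a non-flat surface whose geodesic flow has a smooth first integral $f:S^*M\to\R$ with $df\ne0$ on a dense set. Suppose that no $G^T$ with $T>0$ is the identity on a nonempty open subset of $S^*M$. Then, for every $V$, every orthonormal eigenbasis and every $\e>0$, \eqref{GROWTH} holds along a sequence $\lambda\to\infty$.
\end{theo}

In both settings, a single eigenbasis with $\|\phi_j\|_\infty=O(\lambda_j^{\delta})$ for some $\delta<1/6$ therefore forces flatness. Part (a) solves the first problem near flat tori without any assumption of integrability, genericity or bounded multiplicity.

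Part (b) proves the conjecture of Toth and Zelditch for surfaces, apart from the locally periodic case. For a real analytic metric that case means $G^T=\mathrm{Id}$, which happens only on $S^2$ and $\R P^2$. So the conjecture holds for all other real analytic surfaces.

We do not settle the first problem for all surfaces. On the round sphere and on a general hyperbolic surface, Theorem \ref{GAUSS} gives only $\liminf\|\phi_j\|_\infty\ge\sqrt3$.

Let us describe the proofs. Theorem \ref{GAUSS} rests on two statements about a sequence bounded in $L^4$. The first is analytic:

\medskip
{\it Waves travelling in transversal directions obey Wick's formula. The fourth moment can fall below $3$ only if the quantum limit has atoms in the fibres of $S^*M\to M$.}
\medskip

As in Zygmund's $L^4$ estimate on the torus \cite{Zy}, four frequencies on a circle which sum to zero must cancel in pairs. It remains to show that the intensities of two transversal waves are uncorrelated. Each intensity is the density of an almost conserved current, and the div--curl lemma of Murat and Tartar gives exactly this decorrelation. Gu and Yau \cite{GY} use weak continuity of determinants, for different quantities, in their study of critical points of eigenfunctions.

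The second statement is geometric:

\medskip
{\it The reciprocal of the mass of such an atom is a positive, recurrent Jacobi field.}
\medskip

Its proof uses the transversality of families of geodesics, which was applied to projections of invariant measures in \cite{LL} and related to rectifiability in \cite{HJJL}.

Theorem \ref{RIGID} follows the principle of \cite{TZ,TZ2} that a torus with singular projection carries large quasimodes. The usual obstacle is that a quasimode may be spread over many eigenfunctions. Gomes and Hassell \cite{GH} overcame it for almost every member of certain families of KAM systems. We do so for a fixed metric, using Huang's theorem on rational points near surfaces \cite{Hu}. We then show that {\it every} non-flat metric near a flat one has a suitable torus. Such secondary tori were constructed for generic analytic potentials by Biasco and Chierchia \cite{BC}.

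\section{Background}

\subsection{Quantum limits}\label{QL}

Let $h\to0$ along a sequence. A family $f_h$ bounded in $L^2(M)$ has, along a subsequence, a semiclassical measure on $T^*M$. It is defined as the limit of $\langle Op_h(a)f_h,f_h\rangle$ for $a\in C_c^\infty(T^*M)$; see \cite{Zw}. We consider smooth real functions $u_h$ with
\begin{equation}\label{QM}
\|u_h\|_2=1,\qquad \|(h^2\Delta-1)u_h\|_2=o(h),\qquad \|u_h\|_4=O(1).
\end{equation}
Eigenfunctions of $\Delta+V$ satisfy the first two conditions with $h=1/\lambda_j$.

The semiclassical measure $\mu$ of $u_h$, or quantum limit, is a $G^t$-invariant probability measure on $S^*M$. It is invariant under $\xi\mapsto-\xi$ because $u_h$ is real. Let $\pi:T^*M\to M$ be the projection. By the $L^4$ bound, $\pi_*\mu=\rho\,dA$ with $\rho\in L^2$, and $u_h^2\rightharpoonup\rho$ weakly in $L^2$. We disintegrate $\mu$ and record the masses of the atoms:
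\[
\mu=\int_M\mu_x\,dA(x),\qquad \mu_x(S_x^*M)=\rho(x),\qquad p(x,\xi)=\mu_x(\{\xi\}).
\]
Atoms come in opposite pairs, so
\begin{equation}\label{HALF}
\int p\,d\mu=\int_M\sum_\xi\mu_x(\{\xi\})^2\,dA\le\frac12\int_M\rho^2\,dA .
\end{equation}

After passing to a further subsequence, $u_h^2-\rho$ has a semiclassical measure $\nu$. By the functional calculus, its mass on the zero section $0_M$ is
\begin{equation}\label{NU}
\nu(0_M)=\lim_{R\to\infty}\lim_{h\to0}\|e^{-R^2h^2\Delta}(u_h^2-\rho)\|_2^2 .
\end{equation}

\subsection{Compensated compactness}

We use the div--curl lemma in its planar form.

\begin{theo}[\cite{Mu}]\label{DC}
Let $U\subset\R^2$ be open, and let $A_h\rightharpoonup A$ and $B_h\rightharpoonup B$ in $L^2(U;\C^2)$. If $\operatorname{div}A_h$ and $\operatorname{div}B_h$ are precompact in $H^{-1}_{loc}(U)$, then $\det(A_h,B_h)\to\det(A,B)$ as distributions.
\end{theo}

By Rellich's theorem, the hypothesis holds if the divergences are bounded in $L^{4/3}$.

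\subsection{Jacobi fields}\label{JF}

Give $S^*M$ the Sasaki metric, and let $X$ be the generator of $G^t$. The plane field $X^\perp$ is invariant. Its vectors $\mathbf v$ correspond to solutions of $J''+KJ=0$ along the geodesic, with
\[
|d\pi\,dG^t\mathbf v|=|J(t)|,\qquad |dG^t\mathbf v|^2=J(t)^2+J'(t)^2 .
\]
If $G^t$ is Anosov, then $X^\perp$ is the sum of the stable and unstable lines. In that case $J^2+J'^2\to\infty$ in at least one time direction whenever $J\not\equiv0$. We also use Hopf's theorem \cite{Ho} that a two-torus without conjugate points is flat.

\subsection{Invariant tori}

\begin{defn}
Let $\Lambda\subset S^*M$ be a smoothly embedded invariant two-torus.
\begin{itemize}
\item $\Lambda$ is a {\em KAM torus} if the flow on it is smoothly conjugate to a linear flow with Diophantine frequency vector.
\item $\Lambda$ is {\em twisted} if the differentials of $G^t:S^*M\to S^*M$ at points of $\Lambda$ are not uniformly bounded for $t\in\R$.
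\item $\Lambda$ {\em has a caustic} if $\pi|_\Lambda$ has a critical point.
\item Symplectic coordinates $(\theta,I)\in(\R/2\pi\Z)^2\times\R^2$ on $T^*M$ near $\Lambda=\{I=I_0\}$ are {\em normal of order $N$} if $2\pi I_1,2\pi I_2$ are the periods of $\xi\,dx$ on the tori $\Lambda_I$ of constant $I$, and
\[
|\xi|_g^2=H(I)+r(\theta,I),\qquad r=O(|I-I_0|^N),
\]
with $H$ smooth and homogeneous of degree two.
\end{itemize}
\end{defn}

Near a regular torus of an integrable geodesic flow, action--angle coordinates are normal with $r=0$. For KAM tori we use the Birkhoff normal form (cf. \cite{CV}).

\begin{lem}\label{BNF}
A KAM torus has normal coordinates of every order $N\ge3$. It is twisted if and only if $\det H''(I_0)\ne0$.
\end{lem}

\begin{proof}
Choose angles on $\Lambda$ which linearize the flow. The restriction of $\xi\,dx$ to $\Lambda$ is invariant, so it equals $I_0\cdot d\theta$ for a constant $I_0\ne0$. The neighbourhood theorem for surfaces in contact three-manifolds \cite[\S2.5]{Ge} extends the angles to homogeneous coordinates with $\xi\,dx=I\cdot d\theta$ and $\Lambda=\{I=I_0\}$.

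On $\Lambda$ the vector $\omega=\partial_I|\xi|^2_g$ is constant and Diophantine. Put $\tau=\omega\cdot I/2$ and $s=\det(I_0,I)/\tau$. Then $|\xi|_g^2$ has a Taylor expansion $\tau^2(1+\sum_{j\ge2}b_j(\theta)s^j)$. For $j=2,\dots,N-1$ in turn, solve $\omega\cdot\partial_\theta c_j=b_j-\bar b_j$, where $\bar b_j$ is the mean. With the appropriate sign, the time one map of $\pm\tau s^jc_j$ replaces $b_j$ by $\bar b_j$ and leaves the lower terms unchanged. This gives normal coordinates with $H=\tau^2+\bar b_2(\tau s)^2+\cdots$.

Along $\Lambda$, the linearized Hamiltonian flow is $(\delta\theta,\delta I)\mapsto(\delta\theta+tH''(I_0)\delta I,\delta I)$. On the subspace $\omega\cdot\delta I=0$ it is unbounded exactly when $\bar b_2\ne0$, that is, when $\det H''(I_0)\ne0$.
\end{proof}

We need the following form of the invariant curve theorem.

\begin{theo}[\cite{Mo,He}]\label{KAM}
There are an integer $r_0$ and a number $\e_0>0$ with the following property. Let $\Psi:\R/\Z\times[-1,1]\to\R/\Z\times\R$ be a $C^\infty$ embedding which is $\e_0$-close in $C^{r_0}$ to $(\theta,s)\mapsto(\theta+\alpha+s,s)$ for some $\alpha$. Suppose that every essential simple closed curve meets its image. Then $\Psi$ has a $C^\infty$ invariant graph over $\R/\Z$ on which it is $C^\infty$ conjugate to the rotation by the golden mean.
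\end{theo}

\subsection{Rational points near surfaces}

\begin{theo}[{\cite[Theorem 1]{Hu}}]\label{HUANG}
Let $\mathcal S\subset\R^3$ be a compact smooth surface, possibly with boundary, whose Gaussian curvature does not vanish. For $Q\ge2$ and $0<\delta<1/2$, the number of $(q,\mathbf p)\in\Z\times\Z^3$ with $1\le q\le Q$ and $\operatorname{dist}(\mathbf p/q,\mathcal S)\le\delta/q$ is $O_{\mathcal S,\e}(\delta Q^3+Q^{2+\e})$.
\end{theo}

\section{Fourth moments and quantum limits}

In this section we compute the limit of the fourth moment exactly. We then interpret its only negative term geometrically.

\subsection{A formula for the fourth moment}

\begin{prop}\label{FORMULA}
Let $u_h$ satisfy \eqref{QM}, and let $\mu,\rho,p,\nu$ be as in \S\ref{QL}. Then
\[
\lim_{h\to0}\int_Mu_h^4\,dA=3\int_M\rho^2\,dA-3\int p\,d\mu+\frac32\,\nu(0_M).
\]
\end{prop}

\begin{proof}
Take an isothermal chart, $g=n(x)^2|dx|^2$, and a real cutoff $\chi$ supported in it and equal to $1$ on an open set $U$. Extend $n$ from a neighbourhood of $\operatorname{supp}\chi$ to a smooth positive function on $\R^2$ which is constant at infinity. By a partition of unity, it suffices to prove the formula with a weight $w\in C_c^\infty(U)$ inserted in each term.

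Put $D=-i\nabla$, $v=\chi u_h$, and $v_a=a(hD)v$ for $a\in C_c^\infty(\R^2)$. Young's inequality, \eqref{QM} and the standard $O(h)$ commutator bounds give
\begin{equation}\label{BOUNDS}
\|v_a\|_4=O(1),\qquad\|v_a\|_\infty=O(h^{-1/2}),\qquad\|(|hD|^2-n^2)v_a\|_2=O(h).
\end{equation}
The last bound also holds for $v$.

Fix a real even $a_0\in C_c^\infty$ equal to $1$ on $\{|\xi|^2\le2\max n^2\}$. The function $f=v-v_{a_0}$ has no frequencies in this disc, so
\[
\|f\|_2\le C\|hDf\|_2,\qquad \tfrac12\|hDf\|_2^2\le\langle(|hD|^2-n^2)f,f\rangle\le Ch\|f\|_2 .
\]
Thus $\|f\|_2=O(h)$ and $\|\nabla f\|_2=O(1)$. Since $\|f\|_4^2\le C\|f\|_2\|\nabla f\|_2$,
\begin{equation}\label{CUT}
\|v-v_{a_0}\|_4\to0 .
\end{equation}

\smallskip
\noindent{\bf Step 1: the four-point distribution.}
For a test function $m(x,\xi_1,\dots,\xi_4)$ on $U\times(\R^2)^4$, let $\check m$ be its inverse Fourier transform in the variables $\xi_i$. Set
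\[
T_h(m)=\iint\check m(x,y_1,\dots,y_4)\prod_{i=1}^4v(x-hy_i)\,dy\,dA(x).
\]
H\"older's inequality gives $|T_h(m)|\le C\|v\|_4^4\int\sup_x|\check m|\,dy$. So along a subsequence $T_h$ converges to a distribution $T$, which is symmetric in $\xi_1,\dots,\xi_4$. The answer below does not depend on the subsequence. On products, which span a dense set of test functions,
\[
T_h\Big(w(x)\prod a_i(\xi_i)\Big)=\int w\,v_{a_1}v_{a_2}v_{a_3}v_{a_4}\,dA .
\]

Multiplying such a test function by $\xi_1+\dots+\xi_4$ applies $hD$ to the product $\prod v_{a_i}$. After integration by parts the result is $O(h)$. Multiplying instead by $|\xi_1|^2-n(x)^2$ gives $O(h^{1/2})$, by \eqref{BOUNDS} and H\"older's inequality with exponents $2,\infty,4,4$. Hence
\[
\operatorname{supp}T\subset\{|\xi_1|=\dots=|\xi_4|=n(x),\ \ \xi_1+\dots+\xi_4=0\}.
\]
In particular $T$ can be applied to any smooth function compactly supported in $x$. By \eqref{CUT}, $T(w)=\lim\int wu_h^4\,dA$.

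Four plane vectors of equal length with sum zero split into two opposite pairs. So $\operatorname{supp}T\subset P_2\cup P_3\cup P_4$, where $P_k$ is the part of the above set on which $\xi_k=-\xi_1$. Define a measure on $P_2$ by
\[
W_2(m)=\iiint m(x,\xi,-\xi,\xi',-\xi')\,d\mu_x(\xi)\,d\mu_x(\xi')\,dA(x).
\]
It is finite because $\rho\in L^2$. Define $W_3$ and $W_4$ on $P_3$ and $P_4$ by permuting the variables. Since $\mu_x$ is even, $W_2+W_3+W_4$ is symmetric.

\smallskip
\noindent{\bf Step 2: Wick's formula.}
Consider the currents
\[
\mathbf J_{ab}=v_b\,hDv_a-v_a\,hDv_b .
\]
They are bounded in $L^2$ by \eqref{BOUNDS}. Moreover
\[
hD\cdot\mathbf J_{ab}=v_b(|hD|^2-n^2)v_a-v_a(|hD|^2-n^2)v_b=O_{L^{4/3}}(h),
\]
so $\operatorname{div}\mathbf J_{ab}$ is bounded in $L^{4/3}$. As $v$ is real, the definition of $\mu$ gives
\[
\mathbf J_{ab}\rightharpoonup\int2\xi\,a(\xi)b(-\xi)\,d\mu_x(\xi)\qquad\text{in }L^2(U).
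\]
Apply Theorem \ref{DC} to $\det(\mathbf J_{a_1a_2},\mathbf J_{a_3a_4})$. In terms of $T$, its conclusion is
\begin{equation}\label{WICK}
\det(\xi_1-\xi_2,\xi_3-\xi_4)\,(T-W_2)=0 .
\end{equation}

Take a point of $P_2$ at which the four vectors are not all parallel. There the determinant equals $4\det(\xi_1,\xi_3)\ne0$, and the point lies outside $P_3\cup P_4$. By \eqref{WICK} and symmetry, the distribution $Q=T-W_2-W_3-W_4$ is therefore supported where all four vectors are parallel. That set is the union of three disjoint closed sets $Z_2,Z_3,Z_4$. On $Z_k$ we have $\xi_k=\xi_1$, and the other two vectors equal $-\xi_1$.

By symmetry, the three corresponding parts of $Q$ take the same value $q$ on the function $w(x)$. Thus
\begin{equation}\label{TOTAL}
T(w)=3\int w\rho^2\,dA+3q .
\end{equation}

\smallskip
\noindent{\bf Step 3: the parallel terms.}
Let $b\in C_c^\infty(\{|\xi|<\min n\})$ be even, with $0\le b\le1$ and $b=1$ near $0$. We evaluate $T$ on $m=w(x)b(\xi_1+\xi_2)b(\xi_3+\xi_4)$ in two ways. By \eqref{CUT} and the decomposition $u_h^2=\rho+(u_h^2-\rho)$,
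\[
T(m)=\lim_{h\to0}\int w\,|b(hD)(v^2)|^2\,dA=\int w\rho^2\,dA+\int wb^2\,d\nu .
\]
On the other hand, $m$ vanishes near $Z_2$ and equals $w$ near $Z_3\cup Z_4$. Hence
\[
T(m)=\int w\rho^2\,dA+2\iiint w(x)\,b(\xi+\xi')^2\,d\mu_x(\xi)\,d\mu_x(\xi')\,dA+2q .
\]
Shrink the support of $b$ to the origin. Dominated convergence and the evenness of $\mu_x$ give
\[
\int_{0_M}w\,d\nu=2\int wp\,d\mu+2q .
\]
Substituting in \eqref{TOTAL} completes the proof.
\end{proof}

\subsection{Atoms in the fibres}

\begin{prop}\label{ATOMS}
Let $\mu$ be an invariant probability measure on $S^*M$ with $\pi_*\mu=\rho\,dA$ and $\rho\in L^2$. Let $\mu^a$ be its restriction to $\{p>0\}$. Then $\mu^a$ is invariant. For $\mu^a$-almost every $z$, the geodesic of $z$ carries a Jacobi field $J:\R\to(0,\infty)$ such that
\begin{itemize}
\item $J(t)=1/p(G^tz)$ for almost every $t$;
\item $\liminf(J^2+J'^2)<\infty$, both as $t\to+\infty$ and as $t\to-\infty$.
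\end{itemize}
\end{prop}

We first prove a rectifiability statement.

\begin{lem}\label{RECT}
The measure $\mu^a$ is carried by countably many Lipschitz surfaces, each a union of orbit segments.
\end{lem}

\begin{proof}
The assertion is local in $S^*M$. Choose coordinates $(t,y)$ on $M$ in which the geodesics near a given one are graphs $y=Y(t,\zeta)$ over $|t|\le3$. Here $\zeta=(\zeta_1,\zeta_2)=(Y,\partial_tY)|_{t=0}$ ranges over a small disc.

By invariance, $\mu$ is in this flow box a smooth positive multiple of $dt\,d\sigma(\zeta)$, for some finite measure $\sigma$. So for almost every $t$ we have $Y(t,\cdot)_*\sigma=\rho_t\,dy$, and $\iint\rho_t^2\,dy\,dt<\infty$. Disintegrate $\sigma=\int\sigma_{t,y}\,dy$ along $Y(t,\cdot)$, and put $p_t(\zeta)=\sigma_{t,Y(t,\zeta)}(\{\zeta\})$. Up to a null set, $p>0$ exactly where $p_t(\zeta)>0$. It suffices to cover
\[
\mathcal A=\Big\{\zeta:\int_{-1}^1p_t(\zeta)\,dt>0\Big\}
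\]
by countably many Lipschitz graphs and a $\sigma$-null set.

For $\zeta\ne\zeta'$ put $d=|\zeta-\zeta'|$ and $\delta(t)=Y(t,\zeta)-Y(t,\zeta')$. Write $\zeta'\sim\zeta$ if $\delta$ vanishes somewhere in $[-2,2]$. The geodesic equation and Gronwall's lemma show that $|\delta|+|\delta'|$ is comparable to $d$ and that $|\delta''|\le Cd$. So there are constants $0<c<1<C$ such that:
\begin{itemize}
\item[(i)] if $|\delta(t)|<cd$ for some $|t|\le1$, then $\zeta'\sim\zeta$;
\item[(ii)] $|\{|t|\le1:|\delta(t)|<\e\}|\le C\e/d$ for all $\e>0$;
\item[(iii)] if $\zeta'\sim\zeta$, then $|\{|t|\le3:|\delta(t)|<\e\}|\ge c\e/d$ for all small $\e$.
\end{itemize}

By Fubini's theorem and Young's inequality,
\[
\iint\frac1{2\e}\big|\{|t|\le3:|\delta(t)|<\e\}\big|\,d\sigma(\zeta)\,d\sigma(\zeta')\le\iint\rho_t^2\,dy\,dt .
\]
Fatou's lemma and (iii) give $\iint_{\zeta'\sim\zeta}|\zeta-\zeta'|^{-1}d\sigma\,d\sigma<\infty$. Hence, for $\sigma$-almost every $\zeta$,
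\begin{equation}\label{CONE}
\mathcal E_r(\zeta):=\int_{\zeta'\sim\zeta,\ |\zeta'-\zeta|<r}\frac{d\sigma(\zeta')}{|\zeta-\zeta'|}\longrightarrow0\qquad(r\to0).
\end{equation}

Next let $B$ be an open disc with rational centre and rational diameter $r$. By Lebesgue's differentiation theorem, for almost every $(t,\zeta)$ with $\zeta\in B$,
\[
\lim_{\e\to0}\frac1{2\e}\,\sigma\{\zeta'\in B:|\delta(t)|<\e\}=\sigma_{t,Y(t,\zeta)}(B)\ge p_t(\zeta).
\]
Integrate over $|t|\le1$ and apply Fatou's lemma. The points $\zeta'\sim\zeta$ are controlled by (ii). By (i), the other points contribute only when $d<\e/c$. Therefore
\[
\int_{-1}^1p_t(\zeta)\,dt\le C\mathcal E_r(\zeta)+C\liminf_{s\to0}\frac{\sigma(B(\zeta,s))}s .
\]
Letting $r\to0$ shows that the last lower limit is positive almost everywhere on $\mathcal A$.

Together with \eqref{CONE}, this shows that almost all of $\mathcal A$ is covered by the countably many sets
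\[
\mathcal A_{m,l}=\Big\{\zeta:\ \sigma(B(\zeta,s))\ge \frac sm\ \text{ for all }s\le\frac1l,\quad\mathcal E_{2/l}(\zeta)<\frac c{8m}\Big\}.
\]
Let $\zeta,\zeta'\in\mathcal A_{m,l}$ with $0<d\le1/l$, and suppose that $|\zeta_1-\zeta_1'|<cd/4$. By (i) at $t=0$, every parameter $\zeta''\in B(\zeta',cd/4)$ satisfies $\zeta''\sim\zeta$. This gives $\mathcal E_{2d}(\zeta)\ge c/(8m)$, a contradiction. So $|\zeta_1-\zeta_1'|\ge cd/4$, and $\mathcal A_{m,l}$ is locally contained in a Lipschitz graph over the $\zeta_1$ axis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ATOMS}]
A set of zero Hausdorff measure $\mathcal H^2$ projects to a set of zero area, so $\mu\ll\mathcal H^2$. On any countably $2$-rectifiable Borel set $R\subset S^*M$ we can thus write $\mu|_R=\Theta\,\mathcal H^2|_R$.

Let $j(z)$ be the Jacobian of $\pi$ on the tangent plane $T_zR$. By the area formula \cite[\S3.2]{Fe}, the set $\{j=0\}$ has null projection, and so is $\mu$-null. The same formula shows that the fibre measures of $\mu|_R$ are sums of atoms of mass $\Theta/j$. Hence
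\begin{equation}\label{AREA}
\mu|_R\le\mu^a,\qquad p=\Theta/j\quad\mu\text{-almost everywhere on }R .
\end{equation}

Now let $R$ be the union of the surfaces in Lemma \ref{RECT}, so that $\mu|_R=\mu^a$. Applying \eqref{AREA} to $G^tR$ gives $G^t_*\mu^a\le\mu^a$. The masses agree, so $\mu^a$ is invariant.

Almost every plane $T_zR$ contains $X$. Let $\mathbf v(z)\in T_zR\cap X^\perp$ be the vector of length $1/\Theta(z)$, which is defined up to sign. Then $|d\pi\,\mathbf v|=j/\Theta=1/p$. The Jacobian of $G^t$ on $T_zR$ is $|dG^t\mathbf v|/|\mathbf v|$. So invariance and the area formula give, for each $t$,
\[
dG^t\,\mathbf v(z)=\pm\mathbf v(G^tz)\qquad\text{for $\mu^a$-almost every }z .
\]

Let $J$ be the Jacobi field corresponding to $\mathbf v(z)$. By Fubini's theorem, for almost every $z$ we have $|J(t)|=1/p(G^tz)$ for almost every $t$. Since $\int p\,d\mu\le\int\rho^2\,dA<\infty$, the function $1/|J|$ is locally integrable for almost every $z$. A smooth function with this property has no zeros, and we choose the sign so that $J>0$.

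Finally, $J(k)^2+J'(k)^2=|\mathbf v(G^kz)|^2$ for all $k\in\Z$ and almost every $z$. Poincar\'e recurrence for the sets $\{|\mathbf v|\le C\}$ gives the last assertion.
\end{proof}

\section{Tori with caustics}

\subsection{Quasimodes}

Fix $0<\e<1/10$. Let $\Lambda$ be an invariant torus with a caustic and with normal coordinates of order $N\ge2+2/\e$. Let $\vartheta\in\Z^2$ be its vector of Maslov indices, and put
\[
\mathcal M_h=\{m\in\Z^2:|h(m+\vartheta/4)-I_0|\le h^\e\},\qquad E_m=H(m+\vartheta/4).
\]
For small $h$ we have $\#\mathcal M_h\ge ch^{-2+2\e}$, and $E_m=h^{-2}(1+o(1))$ on $\mathcal M_h$.

\begin{lem}\label{WKB}
For small $h$ and each $m\in\mathcal M_h$ there is $u_m\in C^\infty(M)$ with
\[
\|u_m\|_2+\|(\Delta+V-E_m)u_m\|_2\le C,\qquad\|u_m\|_\infty\ge ch^{-1/6}.
\]
The constants $C$ and $c>0$ do not depend on $h$ or $m$.
\end{lem}

\begin{proof}
For $I=h(m+\vartheta/4)$, the torus $\Lambda_I$ satisfies the Bohr--Sommerfeld--Maslov conditions. Let $u_m$ be the Lagrangian state on it with symbol $|d\theta|^{1/2}$; see \cite{Du,CV}. The tori depend smoothly on $I$, so all estimates are uniform.

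Cut off $r$ to a neighbourhood of $\Lambda$, and quantize it with zero subprincipal symbol. Near $\Lambda$, the operator $h^2\Delta-Op_h(r)$ has principal symbol $H(I)$ and zero subprincipal symbol. The flow of $H(I)$ preserves $|d\theta|^{1/2}$, so the eikonal and first transport equations hold. Thus
\[
(h^2\Delta-Op_h(r)-h^2E_m)u_m=O_{L^2}(h^2).
\]
The first two terms in the expansion of $Op_h(r)u_m$ involve only derivatives of $r$ of order at most two on $\Lambda_I$. These are $O(h^{(N-2)\e})=O(h^2)$. Since $V$ is bounded, the first estimate follows.

Let $z_0$ be a critical point of $\pi|_\Lambda$. Along the orbit of $z_0$, the Jacobian of $\pi|_\Lambda$ with respect to $d\theta$ is a nonzero solution of the Jacobi equation. So it changes sign at $z_0$. Hence $\pi|_{\Lambda_I}$ has a critical point $(x^I,\xi^I)$ which tends to $z_0$ as $I\to I_0$.

Choose coordinates on $M$ with $\partial_{x_1}$ tangent to the geodesic at $\pi(z_0)$. Near $z_0$, the torus $\Lambda_I$ is then parametrized by $(x_1,\xi_2)$ through a generating function $S_I(x_1,\xi_2)$. Let $A$ be a fixed microlocal cutoff to a small neighbourhood of $z_0$. Then
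\[
Au_m(x)=h^{-1/2}\int e^{i(x_2\eta+S_I(x_1,\eta))/h}\,a(x_1,\eta;h)\,d\eta+O(h^\infty),
\]
where $a$ has bounded derivatives and $|a|\ge c$ near $(x_1^I,\xi_2^I)$. At $x=x^I$ and $\eta=\xi_2^I$, the first two $\eta$-derivatives of the phase vanish.

Apply the multiplier $\psi(h^{-1/3}(hD_2-\xi^I_2))$, where $\psi\ge0$ is a fixed bump function supported close to $0$, and evaluate at $x^I$. On the remaining range of integration, the argument of the integrand varies by less than $1$. So the value has modulus at least $ch^{-1/2+1/3}$. Both $A$ and the multiplier are uniformly bounded on $L^\infty$, which proves the second estimate.
\end{proof}

\subsection{From quasimodes to modes}

Let $\mathcal D(h)$ be the number of intervals $[l,l+1)$, $l\in\Z$, which contain some $E_m$ with $m\in\mathcal M_h$.

\begin{lem}\label{MODES}
For every orthonormal eigenbasis of $\Delta+V$ and all small $h$,
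\[
\sum_{\lambda_j\le2/h}\|\phi_j\|_\infty^2\ge c\,h^{-1/3}\,\mathcal D(h).
\]
\end{lem}

\begin{proof}
Write $u_m=\sum c_j\phi_j$. Lemma \ref{WKB} gives $\sum|c_j|^2(1+(\lambda_j^2-E_m)^2)\le C$. By the Cauchy--Schwarz inequality,
\[
ch^{-1/3}\le\|u_m\|_\infty^2\le C\sum_j\frac{\|\phi_j\|_\infty^2}{1+(\lambda_j^2-E_m)^2}.
\]
By Weyl's law and the universal bound $\|\phi_j\|^2_\infty=O(\lambda_j)$, the terms with $\lambda_j>2/h$ contribute $O(h)$. Discard them, choose one $E_m$ from each occupied interval, and add the inequalities. For each $j$, the resulting sum of the weights $(1+(\lambda_j^2-E_m)^2)^{-1}$ is bounded by an absolute constant.
\end{proof}

\begin{prop}\label{BLOWUP}
If the geodesic flow has a twisted KAM torus with a caustic, then \eqref{GROWTH} holds for every $V$, every orthonormal eigenbasis, every $\e>0$ and all large $\lambda$.
\end{prop}

\begin{proof}
We count the pairs $m,m'\in\mathcal M_h$ with $|E_m-E_{m'}|\le1$. After relabelling and changing signs, assume that the first coordinate of $I_0$ is positive.

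The function $\mathcal F(I,I')=H(I)-H(I')$ is homogeneous of degree two. By Lemma \ref{BNF}, its Hessian at $P=(I_0,I_0)$ is nondegenerate. By Euler's identity, $P$ is a null vector of this Hessian, and its orthogonal space is $\ker d\mathcal F(P)$. So the Hessian is nondegenerate on $\ker d\mathcal F(P)/\R P$. This says that the surface
\[
\mathcal S=\{y\in\R^3:\mathcal F(1,y)=0\}
\]
has nonzero Gaussian curvature near the point corresponding to $P$.

Each pair gives a distinct integer vector $(q,\mathbf p)=(4m+\vartheta,4m'+\vartheta)$. Its direction is close to that of $P$, the coordinate $q$ is comparable to $1/h$, and $|\mathcal F(q,\mathbf p)|\le16$. Hence $\operatorname{dist}(\mathbf p/q,\mathcal S)\le Ch/q$. By Theorem \ref{HUANG}, there are $O(h^{-2-\e})$ pairs. The Cauchy--Schwarz inequality now gives
\[
\mathcal D(h)\ge c\,h^{2+\e}(\#\mathcal M_h)^2\ge c\,h^{-2+5\e}.
\]
Apply Lemma \ref{MODES} with $h=2/\lambda$, and recall that $\e$ is arbitrary.
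\end{proof}

\subsection{Potential wells}

Near a resonance, a nearly flat metric is governed by a one-dimensional periodic potential. The next lemma finds twist in any such potential. Its bounds are polynomial, and it makes no assumption on the critical points.

\begin{lem}\label{WELL}
Let $B\ge2$. Let $W:\R\to[-\frac12,\frac12]$ be smooth, with a period at most $B$, and suppose that $|W'''|\le B$ and $\max W-\min W\ge1/B$. Then the Hamiltonian $E=\frac12\eta^2+W(y)$ has a closed orbit in the $(y,\eta)$ plane along which $|\nabla E|\ge B^{-C}$, and whose period satisfies
\[
T\le B^C,\qquad dT/dE\ge1 .
\]
Here $C$ is an absolute constant.
\end{lem}

\begin{proof}
Put $\sigma=B^{-50}$. Divide a period into $N\le2B^{3/2}\sigma^{-1/2}$ intervals of length at most $(\sigma/B)^{1/2}$. On each of them, $W'$ is within $\sigma$ of an affine function. So the part where $|W'|\le\sigma$ lies in a subinterval on which $|W'|\le3\sigma$.

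It follows that $W(\{|W'|\le\sigma\})$ is covered by $N$ intervals of total length at most $3\sigma B\le1/(2B)$. Its complement in the range of $W$ therefore contains an open interval of length at least $\sigma^{1/2}/(8B^{5/2})$.

Fix a global minimum point of $W$. For $\min W<E\le\max W$, let $\Omega(E)$ be the component of $\{W<E\}$ containing it. This is an interval of length $\mathcal L(E)\le B$. The energies for which $|W'|>\sigma$ at both endpoints of $\Omega(E)$ form an open set. By the preceding paragraph, that set has a component $(e_0,e_1)$ of length $d$ with
\begin{equation}\label{GAP}
\sigma^{1/2}/(8B^{5/2})\le d\le1 .
\end{equation}

On $(e_0,e_1)$ the endpoints of $\Omega(E)$ move smoothly outwards. As $E\uparrow e_1$ they tend to the endpoints of $\Omega(e_1)$, at one of which $|W'|\le\sigma$. Thus
\begin{equation}\label{STEEP}
\liminf_{E\uparrow e_1}\mathcal L'(E)\ge1/\sigma .
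\end{equation}

For $E<e_1$ define
\[
T(E)=\sqrt2\int_{\Omega(e_1)\cap\{W<E\}}(E-W)^{-1/2}\,dy .
\]
If $E\in(e_0,e_1)$, the domain of integration is $\Omega(E)$, and $T(E)$ is the period of the orbit over it. Fubini's theorem gives $\int_{-\infty}^{e_1}T\,dE\le3B$, and also Abel's formula
\[
\sqrt2\,\pi\,\mathcal L(w)=\int_{-\infty}^wT(E)(w-E)^{-1/2}\,dE\qquad(e_0<w<e_1).
\]

Choose $e\in(e_0+d/4,e_0+d/2)$ with $T(e)\le12B/d$. Suppose that $T'<1$ on $(e,e_1)$. For $w>e$, the part of Abel's integral over $E<e$ decreases with $w$. Differentiating the remaining part gives
\[
\sqrt2\,\pi\,\mathcal L'(w)\le T(e)(w-e)^{-1/2}+2(w-e)^{1/2}.
\]
Let $w\uparrow e_1$. By \eqref{STEEP} we get $\sqrt2\pi/\sigma\le19Bd^{-3/2}$. With \eqref{GAP}, this implies $\sigma^{-1/4}\le100B^{19/4}$, which is false.

So $T'(E_0)\ge1$ for some $E_0\in(e,e_1)$. At each point of the corresponding orbit, either $W>e_0$ and $|W'|>\sigma$, or $W\le e_0$ and $\eta^2\ge d/2$. This bounds $|\nabla E|$ from below. It also gives $T(E_0)\le C(Bd^{-1/2}+\sigma^{-1})$.
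\end{proof}

\subsection{Metrics close to a flat one}

\begin{prop}\label{SECONDARY}
There is an integer $k$ such that every flat metric on $T^2$ has a $C^{k+2}$ neighbourhood in which each smooth non-flat metric has a twisted KAM torus with a caustic.
\end{prop}

\begin{proof}
Solving the linear equation for the uniformizing factor, we write the metric as $(1+F)(dx^2+dy^2)$ on $\R^2/L$. By elliptic estimates, $\|F\|_{C^k}$ is as small as we please. The covolume and the shortest vector of $L$ stay between fixed positive bounds. After rescaling $L$ we may assume $\int F=0$. Put $a=\|F\|_\infty$, which is positive because the metric is not flat.

We write $A\preceq A'$, or $A=\tilde O(A')$, for
\[
|A|\le C_k\,a^{-C/k}A'.
\]
Here $C$ is absolute, and $C_k$ depends only on $k$ and the flat metric. Apart from Step 1, we use only derivatives up to a fixed order $r_1$, determined by the integer $r_0$ of Theorem \ref{KAM}. Interpolation gives $\|F\|_{C^{r_1}}\preceq a$. We choose $k$ so large that all the exponents $C/k$ below are less than $1/100$. Then we take the neighbourhood, and hence $a$, small.

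\smallskip
\noindent{\bf Step 1: a dominant resonance.}
The absolute values of the Fourier coefficients of $F$ with frequency larger than $R$ sum to at most $C_kR^{2-k}$. This is less than $a/2$ for some $R\preceq1$. Hence some nonzero frequency of length $\preceq1$ has a coefficient of modulus $\succeq a$.

Rotate this frequency onto the $y$ axis. Then $L$ contains a primitive vector $(\ell,0)$ with $c\le\ell\preceq1$. Define
\[
W(y)=-\frac1{2a\ell}\int_0^\ell F(x,y)\,dx .
\]
This function has period $\operatorname{covol}(L)/\ell$ and retains the chosen Fourier mode. So it satisfies the hypotheses of Lemma \ref{WELL} with some $B\preceq1$.

\smallskip
\noindent{\bf Step 2: the return map.}
Work on the cylinder $\R^2/\Z(\ell,0)$, and use $x$ as time. Write unit covectors as $\xi\,dx+\sqrt a\,\eta\,dy$, with $|\eta|\le4$ and $\xi=(1+F-a\eta^2)^{1/2}$. The geodesic equations become the Hamiltonian system
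\[
\frac{dy}{dx}=\sqrt a\,\frac\eta\xi,\qquad\frac{d\eta}{dx}=\sqrt a\,\frac{\partial_yF}{2a\xi}.
\]
Let $\mathcal P$ be its time $\ell$ map on $\{|\eta|\le3\}$. The vector field and its derivatives are $\tilde O(\sqrt a)$, and $\xi=1+\tilde O(a)$. Therefore, in $C^{r_0+1}$,
\[
\mathcal P(y,\eta)=(y,\eta)+\sqrt a\,\ell\,(\eta,-W'(y))+\tilde O(a).
\]
The time $\sqrt a\,\ell$ map of $E=\frac12\eta^2+W$ has the same expansion.

\smallskip
\noindent{\bf Step 3: an invariant curve.}
Take the orbit given by Lemma \ref{WELL}, and let $E_0$ be its energy. Its length is $\preceq1$, and $|\nabla E|\succeq1$ along it. So it is covered by $\preceq1$ discs of radius $\succeq1$, in each of which $(E,y)$ or $(E,\eta)$ is a coordinate system. In these coordinates, time is given by $\int dy/\eta$ or by $-\int d\eta/W'$.

It follows that the neighbouring orbits fill an annulus $|E-E_0|\le\delta_0$ with $\delta_0\succeq1$. On this annulus the period $T(E)$, and the time $t$ measured from a fixed transversal, have derivatives $\preceq1$. We also have $T\succeq1$, since the velocity makes a full turn at an angular speed at most $\sup\|\nabla^2E\|$. Put $\theta=t/T(E)\in\R/\Z$. The Jacobian of $(\theta,E)$ is $\pm1/T$, so the inverse change of coordinates also has derivatives $\preceq1$. Thus, in $C^{r_0+1}$,
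\[
\mathcal P(\theta,E)=\big(\theta+\sqrt a\,\ell/T(E),\,E\big)+\tilde O(a).
\]

Substitute $E=E_0-a^{1/6}s$ with $|s|\le2$. For a constant $\alpha$ we obtain
\[
\mathcal P(\theta,s)=(\theta+\alpha+\gamma s,\,s)+\tilde O(a^{5/6}),\qquad\gamma=a^{2/3}\ell\,\frac{T'(E_0)}{T(E_0)^2}.
\]
Since $a^{2/3}\preceq\gamma\preceq a^{2/3}$, the error is $o(\gamma)$ in $C^{r_0+1}$ as $a\to0$.

Let $N=\lfloor1/\gamma\rfloor$ and $\Psi=\mathcal P^N$. In a frame rotating by $\alpha$ at each step, every factor of $\Psi$ has the form $\mathrm{Id}+\gamma((s,0)+o(1))$. By the discrete Gronwall lemma, on $|s|\le1$,
\[
\Psi(\theta,s)=(\theta+N\alpha+s,\,s)+o(1)\qquad\text{in }C^{r_0}.
\]
Both $\mathcal P$ and $\Psi$ preserve the area enclosed by a closed curve in the $(y,\eta)$ plane. So an essential simple closed curve in this annulus meets its image under either map. Theorem \ref{KAM} gives a smooth $\Psi$-invariant graph $\Gamma$.

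The curves $\Gamma$ and $\mathcal P(\Gamma)$ are minimal sets of $\Psi$ and they meet, so they coincide. In the linearizing coordinate, $\mathcal P|_\Gamma$ commutes with an irrational rotation, and so it is a rotation. Its angle is Diophantine, because $N$ times this angle is the golden mean modulo $1$.

\smallskip
\noindent{\bf Step 4: the torus.}
The orbits through $\Gamma$ form a smooth torus over the cylinder. By the Diophantine condition, the return time is cohomologous to a constant. So the flow on this torus is conjugate to a Diophantine linear flow. Its translates under the deck group are distinct minimal sets, hence disjoint. It therefore projects to a KAM torus $\Lambda\subset S^*T^2$.

At a maximum of $y$ on $\Gamma$, the tangent to $\Gamma$ lies in $\ker d\pi$. Thus $\Lambda$ has a caustic.

Finally, let $\mathbf e_1$ be a nonzero $\Psi$-invariant tangent field on $\Gamma$. Let $\mathbf e_2$ be the multiple of $\partial_s$ with $dy\wedge d\eta\,(\mathbf e_1,\mathbf e_2)=1$. Then $d\Psi\,\mathbf e_2=\mathbf e_2+\beta\,\mathbf e_1$. The function $\beta$ has no zeros, because the $\theta$-component of $\partial_s\Psi$ is close to $1$. Hence $d\Psi^l\mathbf e_2$ grows linearly in $l$, and $\Lambda$ is twisted.
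\end{proof}

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{GAUSS}}

Put $h=1/\lambda_j$ and $u_h=\phi_j$. In (a) and (c) we may assume that the lower limit is finite. We pass to a subsequence which attains it and for which $\mu$ and $\nu$ exist.

\smallskip
(a) We claim that $\mu^a=0$. This is clear if $\mu$ is Liouville measure. If the flow is Anosov, the Jacobi fields of Proposition \ref{ATOMS} cannot exist, by \S\ref{JF}.

If $K\ge0$, such a field is positive and concave on $\R$. If $K\le0$, it is convex and has finite lower limits at $\pm\infty$. In either case it is constant, so $K$ vanishes along the geodesic. Thus $\pi_*\mu^a$ is carried by $\{K=0\}$. This set has zero area and $\pi_*\mu^a\le\rho\,dA$, which proves the claim.

Since $\int\rho\,dA=1$, Proposition \ref{FORMULA} now becomes
\begin{equation}\label{EXCESS}
\lim\int u_h^4\,dA=3+3\int(\rho-1)^2\,dA+\frac32\,\nu(0_M)\ \ge\ 3 .
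\end{equation}

(b) Suppose that $\int\phi_j^4\,dA\to3$. By \eqref{EXCESS}, every subsequence has a further subsequence with $\rho=1$ and $\nu(0_M)=0$. Since $\|e^{-r^2\Delta}(\phi_j^2-1)\|_2$ decreases with $r$, \eqref{PLANCK} follows from \eqref{NU}.

Conversely, \eqref{PLANCK} and a diagonal argument give
\begin{equation}\label{VAR}
\lim_{R\to\infty}\limsup_{h\to0}\|e^{-R^2h^2\Delta}(u_h^2)-1\|_2=0 .
\end{equation}
Fix $R\ge1$ for which the upper limit is finite. The local elliptic estimate and the lower bound for the heat kernel near the diagonal give
\[
u_h(x)^2\le Ch^{-2}\int_{B(x,h)}u_h^2\,dA\le C_R\,e^{-R^2h^2\Delta}(u_h^2)(x).
\]
So the sequence is bounded in $L^4$. Take any subsequence for which $\mu$ and $\nu$ exist. For each fixed $R$ we have $e^{-R^2h^2\Delta}(u_h^2)\rightharpoonup\rho$, so \eqref{VAR} forces $\rho=1$. Then \eqref{NU} gives $\nu(0_M)=0$, and the limit in \eqref{EXCESS} is $3$.

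\smallskip
(c) Proposition \ref{FORMULA} and \eqref{HALF} give
\[
\lim\int u_h^4\,dA\ge\frac32\int\rho^2\,dA\ge\frac32 .
\]
If equality holds, then $\rho=1$, and $p=1/2$ holds $\mu$-almost everywhere. By Proposition \ref{ATOMS}, the constant $2$ is a Jacobi field along $\mu$-almost every geodesic. So $K=0$ almost everywhere for $\pi_*\mu=dA$, and $g$ is flat.

Conversely, a flat torus or Klein bottle has eigenfunctions $\sqrt2\cos\langle k,x\rangle$ of arbitrarily large frequency, and these have fourth moment $3/2$. \qed

\subsection{Proof of Theorem \ref{RIGID}}

Part (a) follows from Propositions \ref{SECONDARY} and \ref{BLOWUP}.

For (b), consider the components of the regular levels of $f$. They are Liouville tori, and by Sard's theorem their union is dense in $S^*M$.

Suppose that none of them has a caustic. Then each of them covers $M$. Each geodesic on them carries a Jacobi field without zeros, and so has no conjugate points. Having conjugate points is an open condition, so $M$ has none at all. By Hopf's theorem $g$ is flat, contrary to our assumption.

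Hence some Liouville torus $\Lambda$ has a caustic. As in Lemma \ref{WKB}, so do all nearby tori. In action--angle coordinates we have $|\xi|_g^2=H(I)$, and $\det H''$ vanishes exactly where the curve $\{H=1\}$ has zero curvature. There are two cases.

\smallskip
\noindent{\bf Case 1: $\det H''$ does not vanish identically near $I_0$.}
Near a point where $\det H''\ne0$, the direction of $H'(I)$ varies over an interval. Choose a torus there on which $H'(I)$ is Diophantine. It is a twisted KAM torus with a caustic, and Proposition \ref{BLOWUP} applies.

\smallskip
\noindent{\bf Case 2: $\det H''\equiv0$ near $I_0$.}
Then $\{H=1\}$ is a line, so $H=(\omega\cdot I/2)^2$ with $\omega$ constant. If $\omega_1$ and $\omega_2$ were rationally dependent, some $G^T$ would be the identity near $\Lambda$. So $\alpha=\omega_1/\omega_2$ is irrational.

Let $q$ be the denominator of a convergent of $\alpha$, and put $h=1/q$. Then $\operatorname{dist}(l\alpha,\Z)\ge1/(2q)$ for $0<|l|<q$. For large $q$, distinct $m,m'\in\mathcal M_h$ satisfy $|m-m'|<q$. Therefore $|\omega\cdot(m-m')|\ge ch$, and so $|E_m-E_{m'}|\ge c$. Thus
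\[
\mathcal D(h)\ge c\,\#\mathcal M_h\ge c\,h^{-2+2\e}.
\]
Since $\e$ is arbitrary, Lemma \ref{MODES} gives \eqref{GROWTH} along the sequence $\lambda=2q$. \qed

\section{Problems and Conjectures}

\subsection{Bounded eigenbases on surfaces}

The results above support the following form of the question of Toth and Zelditch.

\medskip
\noindent{\sc Conjecture.} {\it A closed surface with a uniformly bounded orthonormal eigenbasis is flat.}
\medskip

By Proposition \ref{BLOWUP}, a counterexample has no twisted KAM torus with a caustic. In particular it has no elliptic closed geodesic of twist type, since the KAM tori in a thin tube around such a geodesic cannot cover $M$. Blow-up in the presence of stable elliptic orbits was anticipated in \cite[\S4.3]{TZ}. The round sphere and general surfaces of negative curvature remain open.

\subsection{Higher moments}

Is $\liminf\int\phi_j^{2k}\,dA\ge(2k-1)!!$ for every $k$ in negative curvature? This would imply $\|\phi_j\|_\infty\to\infty$. Our argument stops at $k=2$, because six vectors on a circle can sum to zero without cancelling in pairs. For $k=2$, Theorem \ref{GAUSS}(b) reduces the missing upper bound to the equidistribution statement \eqref{PLANCK}.

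\subsection{Higher dimensions}

Are flat metrics on $T^n$, $n\ge3$, isolated among metrics with a bounded eigenbasis, in the sense of Theorem \ref{RIGID}(a)? Our proof uses the fact that the quasi-eigenvalues $E_m$ have average multiplicity $O(\lambda^\e)$. In dimension $n$, a nondegenerate rational quadratic form has multiplicities of order $\lambda^{n-2}$, so a twist condition alone no longer separates the quasimodes.

\end{document}
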